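\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\KL}{\mathsf H}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Id}{\operatorname{Id}}

\title{Uniqueness of gradient phases for convex interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A gradient field with continuous values and a convex interaction is expected to have a single phase at each slope. This is known for uniformly convex interactions, and for scalar nearest-neighbor models, where the order of the real line can be used. We prove it for vector-valued fields with finite-range convex interactions, in every dimension. The interaction may be any finite convex function of at least quadratic growth, or any closed convex function with bounded domain, so flat pieces, corners and hard constraints are allowed. At each interior slope the free energy has a unique minimizer, and the surface tension is strictly convex. Under a polynomial growth condition the minimizer is also the only tempered ergodic Gibbs measure with that slope.

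The proof drives the F\"ollmer processes of two minimizers by the same Brownian motion. As an application, we show that smooth convex interactions of polynomial growth satisfy the Brascamp--Lieb inequality of the Gaussian free field, with no lower bound on their Hessian.
\end{abstract}
\maketitle

\section{Introduction}
Gradient models describe random interfaces and elastic bodies by a field $\varphi:\Z^d\to\R^m$ whose energy depends only on its increments. A first question about such a model is whether the macroscopic slope determines the microscopic statistics. The classical result is due to Funaki and Spohn \cite{FS}. If $m=1$ and the energy is $\sum_eV(\nabla\varphi(e))$, with $V$ even and $c\le V''\le C$, then each slope carries exactly one tempered ergodic Gibbs measure. Their proof runs two Langevin dynamics with the same noise. Uniform convexity dissipates the difference of the two fields at a rate comparable to its Dirichlet energy.

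Sheffield \cite{Sh} removed the uniform convexity for scalar nearest-neighbor models. He proved that the surface tension is strictly convex and that the free energy has a unique minimizer at each interior slope. His cluster swapping compares two surfaces according to which one is higher. Such a comparison is not available when $m\ge2$, and it also fails for general many-body interactions when $m=1$. To our knowledge, uniqueness has remained open for convex models that have neither uniform convexity nor monotonicity. A basic example is a uniformly random Lipschitz map from $\Z^d$ to $\R^2$.

In this paper we show that convexity is enough. Suppose that we observe a log-concave random vector $X$ through Gaussian noise. The observation $Y_t=tX+W_t$ solves
\begin{equation}\label{eq:sde}
dY_t=a(t,Y_t)\,dt+dB_t,\qquad a(t,Y_t)=\EE[X|Y_t],
\end{equation}
and $a(t,\cdot)$ is $\frac1t$-Lipschitz. Hence, for two solutions with the same Brownian motion, $|Y_t^1-Y_t^2|/t$ cannot increase. Nothing forces it to decrease, but we will not need it to. For small $t$ it is comparable to the difference of two conditional means, while at $t=\infty$ it is the difference of two samples. Conditional expectation is an orthogonal projection, so the two differences must coincide. In infinite volume this says that any two phases have the same fluctuations and differ by an independent shift. A separate argument then rules out the shift.

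\subsection{Minimal measures}
Fix $d,m\ge1$ and let $\Lambda_N=\{0,\dots,N-1\}^d$. For a box $\Lambda$, let $E_\Lambda$ be the space of maps $\Lambda\to\R^m$ modulo constants, with the Dirichlet norm $|\varphi|^2=\sum_{e\subset\Lambda}|\nabla\varphi(e)|^2$. Let $\Omega$ be the space of maps $\Z^d\to\R^m$ modulo constants, with the product topology. Fix a cube $Q=\Lambda_r$ with $r\ge2$. The formal Hamiltonian is
\[
H(\varphi)=\sum_{x\in\Z^d}U(\varphi_{x+Q}).
\]

\begin{definition}
A \emph{convex interaction} is a lower semicontinuous convex function $U:E_Q\to\R\cup\{+\infty\}$ such that $U(\varphi)\ge c|\varphi|^2-C$ for some $c,C>0$, and such that $\dom U=\{U<\infty\}$ is either all of $E_Q$ or a bounded set with nonempty interior.
\end{definition}

For $u\in\R^{m\times d}$ put $\ell_u(x)=ux$. Let $\mathcal U$ be the open convex set of slopes $u$ for which $\ell_u$ lies in the interior of $\dom U$. When $U$ is finite, every slope is in $\mathcal U$.

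Let $\mu$ be a stationary probability measure on $\Omega$ with $\EE_\mu U<\infty$. Its \emph{slope} is the matrix $u$ with $\EE_\mu\varphi=\ell_u$. Its \emph{free energy} is
\[
f(\mu)=\EE_\mu U-S(\mu),\qquad S(\mu)=\lim_{N\to\infty}N^{-d}h(\mu_{\Lambda_N}),
\]
where $h$ is differential entropy. The \emph{surface tension} $\sigma(u)$ is the infimum of $f$ over measures of slope $u$, and a measure attaining it is called \emph{minimal}.

We call $\mu$ a \emph{Gibbs measure} if, for every box $B$, the conditional law of $\varphi_B$ given $\varphi$ outside $B$ has density proportional to $\exp(-\sum U(\varphi_{x+Q}))$. The sum runs over the cubes that meet $B$, and heights are measured from a site outside $B$.

\begin{theorem}[Uniqueness of minimal measures]\label{thm:main}
Let $U$ be a convex interaction.
\begin{enumerate}[(i)]
\item For every $u\in\mathcal U$ there is exactly one minimal measure $\mu_u$ of slope $u$. It is an ergodic Gibbs measure, and its finite-dimensional marginals are log-concave.
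\item The surface tension $\sigma$ is strictly convex on $\mathcal U$.
\end{enumerate}
\end{theorem}

The following cases illustrate the theorem. A nearest-neighbor energy is put in the above form by sharing each edge among the cubes that contain it.
\begin{itemize}
\item \emph{Lipschitz maps.} The only interaction is the constraint $\nabla\varphi(e)\in K$, where $K\subset\R^m$ is a symmetric convex body. For $m=1$ this is the hammock potential, which is covered by \cite{Sh}. For every $m$, we find that a uniformly random Lipschitz map on $\Lambda_N$, seen from a random site, has a limit (Remark \ref{rem:free}).
\item \emph{Slack springs.} The energy is $\sum_e(|\nabla\varphi(e)|-1)_+^p$ with $p\ge2$ and $m\ge2$. It vanishes on an open set of configurations, and yet the surface tension is strictly convex.
\item \emph{Many-body energies.} The energy is $\sum_xV(\nabla_1\varphi(x),\dots,\nabla_d\varphi(x))$, where $V$ is any finite convex function of the gradient matrix with at least quadratic growth. Such models need not be monotone even when $m=1$.
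\end{itemize}

\subsection{Gibbs measures and finite volume}
For finite interactions of polynomial growth, minimality need not be assumed. Let $\mu_{N,u}$ be the model on the torus with slope $u$. That is, $\varphi=\ell_u+\psi$ with $\psi:(\Z/N\Z)^d\to\R^m$ taken modulo constants, and the density is proportional to $\exp(-\sum_{x\in\Lambda_N}U(\varphi_{x+Q}))$. We write $\KL(\cdot|\cdot)$ for relative entropy.

\begin{theorem}[Uniqueness of Gibbs measures]\label{thm:gibbs}
Let $U$ be a convex interaction with $U(\varphi)\le C(1+|\varphi|^p)$ for some $p\ge2$, and let $u\in\R^{m\times d}$.
\begin{enumerate}[(i)]
\item The measure $\mu_u$ is the only ergodic Gibbs measure of slope $u$ whose gradients have a finite $p$-th moment.
\item If $\kappa_N$ are translation-invariant measures with $\KL(\kappa_N|\mu_{N,u})=o(N^d)$ along a sequence $N\to\infty$, then $\kappa_N\to\mu_u$ weakly along it. In particular $\mu_{N,u}\to\mu_u$.
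\end{enumerate}
\end{theorem}

Part (i) with $p=2$ contains the uniqueness theorem of \cite{FS}. Table \ref{tab} compares our results with earlier work on convex and monotone models. For vector-valued fields, Koteck\'y and Luckhaus \cite{KL} constructed the free energy and local Gibbs states without any convexity assumption, but did not obtain uniqueness. For the one-dimensional log-gas, Erbar, Huesmann and Lebl\'e \cite{EHL} proved uniqueness of the free energy minimizer by optimal transport, using the strict convexity of the interaction.

\begin{table}[h]
\small
\begin{tabular}{llll}
\toprule
& Field & Interaction & Conclusion\\
\midrule
\cite{FS,DGI} & scalar & nearest-neighbor, uniformly convex & uniqueness, $\sigma$ strictly convex\\
\cite{Sh} & scalar & nearest-neighbor, convex & uniqueness, $\sigma$ strictly convex\\
\cite{LT} & scalar & Lipschitz, stochastically monotone & $\sigma$ strictly convex\\
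This paper & vector & finite-range, convex & uniqueness, $\sigma$ strictly convex\\
\bottomrule
\end{tabular}
\caption{Results for gradient fields with continuous values.}\label{tab}
\end{table}

\begin{remark}
Under hard constraints we prove uniqueness among minimal measures, and we do not show that every ergodic Gibbs measure is minimal. We also do not treat interactions of subquadratic growth, or hard constraints with unbounded domain.
\end{remark}

\subsection{Fluctuations}
For uniformly convex interactions, the Brascamp--Lieb inequality \cite{BL} bounds all variances in terms of the Gaussian free field. Without uniform convexity, bounds on height fluctuations are known for several classes of even potentials \cite{MP,Da,Se}. Our uniqueness theorem is qualitative, but together with the recent proof of the Kannan--Lov\'asz--Simonovits conjecture it yields the full inequality.

\begin{theorem}[Brascamp--Lieb inequality]\label{thm:BL}
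Let $U$ be a finite $C^2$ convex interaction whose Hessian grows at most polynomially, and let $u\in\R^{m\times d}$. There is a constant $C$ such that, for all large $N$ and all smooth Lipschitz functions $F$ of $\psi$ that are invariant under adding constants,
\[
\Var_{\mu_{N,u}}[F]\le C\,\EE_{\mu_{N,u}}\big\langle\partial F,(-\Delta)^{-1}\partial F\big\rangle .
\]
Here $\partial F=(\partial F/\partial\psi(x))_x$ and $\Delta$ is the Laplacian of the torus. Consequently, $\EE_{\mu_u}|\varphi(x)-\varphi(0)-ux|^2$ is bounded when $d\ge3$ and is $O(\log|x|)$ when $d=2$.
\end{theorem}

The proof applies Theorem \ref{thm:gibbs} to a pair of fields, so it uses the vector-valued case even when $m=1$.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects facts about entropy and about equation \eqref{eq:sde}. Section \ref{sec:coupling} proves the coupling estimate in finite dimensions. Section \ref{sec:unique} passes to infinite volume and proves Theorem \ref{thm:main}. Theorems \ref{thm:gibbs} and \ref{thm:BL} are proved in Sections \ref{sec:gibbs} and \ref{sec:BL}.

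\section{Preliminaries}\label{sec:prelim}
Constants $c,C$ may depend on the model and on the stationary measures under consideration, but never on $N$. For a random vector we write $\|X\|=(\EE|X|^2)^{1/2}$. Lebesgue measure on $E_\Lambda$ is defined by taking as coordinates the gradients along a spanning tree. It does not depend on the tree. We write $h$, $S$ and $f$ both for a random field and for its law.

\subsection*{Entropy and local limits}
The two lemmas below are versions of the usual variational principle. We prove them because our interactions are more general than those in \cite{Sh}. Put
\[
H_N(\varphi)=\sum_{x+Q\subset\Lambda_N}U(\varphi_{x+Q})\ge c|\varphi|^2-CN^d,\qquad \varphi\in E_{\Lambda_N}.
\]
Gaussians maximize entropy under a second moment constraint. Hence a random $\varphi\in E_{\Lambda_N}$ satisfies
\begin{equation}\label{eq:maxent}
h(\varphi)\le CN^d\log\big(2+N^{-d}\|\varphi\|^2\big).
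\end{equation}

Random fields $\varphi_N\in E_{\Lambda_N}$ \emph{converge locally} to $\mu$ if, for each $L$, the restriction of $\varphi_N$ to a uniformly chosen translate of $\Lambda_L$ inside $\Lambda_N$ converges in law to $\mu_{\Lambda_L}$. If $\|\varphi_N\|^2\le CN^d$, then subsequential local limits exist by tightness. They are stationary, and the averaged mean gradients converge to their slope.

\begin{lemma}\label{lem:entropy}
If $\|\varphi_N\|^2\le CN^d$ and $\varphi_N$ converges locally to $\mu$, then the limit defining $S(\mu)$ exists in $[-\infty,\infty)$ and
\[
\limsup_N N^{-d}h(\varphi_N)\le S(\mu).
\]
Moreover, any sequence with $\EE H_N(\varphi_N)-h(\varphi_N)\le CN^d$ satisfies $\|\varphi_N\|^2\le C'N^d$. Along a locally convergent subsequence, its limit $\mu$ satisfies
\begin{equation}\label{eq:lsc}
f(\mu)\le\liminf_N N^{-d}\big(\EE H_N(\varphi_N)-h(\varphi_N)\big).
\end{equation}
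\end{lemma}

\begin{proof}
Fix $L\ge2$ and a translate of the standard tiling of $\Z^d$ by boxes of side $L$. Split $\Lambda_N$ into the tiles it contains and the remaining single sites. Join these pieces by a tree with $k=(1+o(1))N^dL^{-d}$ edges.

The restrictions to the tiles and the gradients on these $k$ edges are volume-preserving coordinates on $E_{\Lambda_N}$. The $k$ gradients have joint entropy at most $Ck\log(2+N^d/k)$. Use subadditivity of $h$, average over the $L^d$ tilings, and then use concavity of $h$. Since $h$ is upper semicontinuous under weak convergence with bounded second moments,
\[
\limsup_N N^{-d}h(\varphi_N)\le L^{-d}\big(h(\mu_{\Lambda_L})+C\log L\big).
\]
Applied to $\varphi_N\sim\mu_{\Lambda_N}$, this shows that the limit $S(\mu)$ exists. Letting $L\to\infty$ gives the first claim.

The second moment bound follows from \eqref{eq:maxent} and the lower bound on $H_N$. Finally, \eqref{eq:lsc} holds because $U$ is lower semicontinuous and bounded below.
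\end{proof}

The functional $f$ is affine, since the entropy of a mixture of two laws differs from the corresponding average of their entropies by at most $\log2$. So $\sigma$ is convex. It is bounded below by \eqref{eq:maxent}. It is finite on $\mathcal U$, as one sees by adding small independent uniform variables to $\ell_u$. Applying \eqref{eq:lsc} to restrictions of a minimizing sequence to large boxes shows that a minimal measure exists for each $u\in\mathcal U$.

Let $f_*=\inf_u\sigma(u)$, and call $\mu$ a \emph{minimizer} if $f(\mu)=f_*$. Let $\nu_N$ be the model with free boundary conditions, with density $e^{-H_N}/\mathcal Z_N$ on $E_{\Lambda_N}$. This measure is log-concave.

\begin{lemma}\label{lem:free}
Suppose that $\mathcal U\ne\emptyset$. Every subsequential local limit of $\nu_N$ is a minimizer. Every minimizer $\mu$ satisfies $\KL(\mu_{\Lambda_N}|\nu_N)=o(N^d)$ and is a Gibbs measure.
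\end{lemma}

\begin{proof}
For any stationary $\mu$ with finite free energy,
\[
0\le\KL(\mu_{\Lambda_N}|\nu_N)=N^d\big(f(\mu)+o(1)\big)+\log\mathcal Z_N .
\]
Thus $\EE_{\nu_N}H_N-h(\nu_N)=-\log\mathcal Z_N\le N^d(f_*+o(1))$. By \eqref{eq:lsc}, every subsequential local limit of $\nu_N$ is a minimizer, and $N^{-d}\log\mathcal Z_N\to-f_*$. The relative entropy estimate follows.

Now let $B$ be a box, and let $B^+$ be a box containing all cubes that meet $B$. Place $k\ge cN^d$ disjoint translates $B_j^+$ of $B^+$ in $\Lambda_N$. Under $\nu_N$, given the field outside $\bigcup_jB_j$, the fields in the boxes $B_j$ are independent and follow the Gibbs kernels $\gamma_{B_j}$.

We apply the chain rule, then superadditivity of relative entropy with respect to a product measure, and then convexity and stationarity. This gives
\[
\KL(\mu_{\Lambda_N}|\nu_N)\ge k\,\EE_\mu\,\KL\Big(\mu\big(\varphi_B\in\cdot\mid\varphi_{B^+\setminus B}\big)\,\Big|\,\gamma_B\big(\cdot\mid\varphi_{B^+\setminus B}\big)\Big).
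\]
For a minimizer the expectation on the right must vanish. Letting $B^+\uparrow\Z^d$ shows that $\mu$ is a Gibbs measure.
\end{proof}

\subsection*{The F\"ollmer process}
Let $\nu$ be a probability measure on $\R^n$ with finite second moment. For $t>0$ and $y\in\R^n$ define
\[
d\nu_{t,y}(x)\propto e^{\langle y,x\rangle-t|x|^2/2}\,d\nu(x),\qquad a_\nu(t,y)=\int x\,d\nu_{t,y}(x).
\]
Let $X\sim\nu$, let $W$ be an independent Brownian motion, and put $Y_t=tX+W_t$. This is the process behind Eldan's stochastic localization \cite{El}. Up to a deterministic change of time and scale it is the F\"ollmer process of $\nu$ \cite{Fo,Le}. We use the following standard facts; see \cite{EM,KP}.

\begin{enumerate}[(F1)]
\item Given $(Y_s)_{s\le t}$, the law of $X$ is $\nu_{t,Y_t}$. The process $Y$ solves \eqref{eq:sde} with $a=a_\nu$ for some Brownian motion $B$, and $Y_t/t\to X$. The drift is smooth for $t>0$. Pathwise uniqueness therefore holds, and the solution started from $Y_s$ at a time $s>0$ is strong.
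\item The mutual information satisfies $I(X;Y_t)\le\frac t2\|X\|^2$.
\item If $\nu$ is log-concave, then $\nu_{t,y}$ satisfies the Poincar\'e inequality with constant $1/t$ and Talagrand's inequality $W_2^2(\cdot,\nu_{t,y})\le\frac2t\KL(\cdot|\nu_{t,y})$ \cite{BL,BGL}. The derivative of $a_\nu(t,\cdot)$ is $\Cov(\nu_{t,y})$, so this map is $\frac1t$-Lipschitz.
\item If $\nu$ is log-concave and $Y'$ is the process of another measure $\nu'$, then
\[
\int_0^\infty\big\|a_{\nu'}(t,Y_t')-a_\nu(t,Y_t')\big\|^2dt\le2\,\KL(\nu'|\nu).
\]
Indeed, by Girsanov's theorem half the integral over $[s,T]$ is at most the relative entropy of the two path laws. By data processing, this is at most $\KL(\nu'|\nu)$.
\end{enumerate}

\section{Coupling of F\"ollmer processes}\label{sec:coupling}
In this section we compare two measures that are close in entropy to the same log-concave measure. We show that their samples nearly agree once their conditional means are subtracted.

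The ingredients have been used before. Mikulincer and Shenfeld \cite{MS} treat the solution of \eqref{eq:sde} as a map on Wiener space and derive its contraction properties from (F3). The monotonicity of $|Y_t^1-Y_t^2|/t$ appears in the parallel coupling of Klartag and Lehec \cite{KLe}. A common Brownian motion for two measures was used for stability estimates by Eldan and Mikulincer \cite{ElM}. What we need here is an estimate that involves neither a Poincar\'e constant nor a bound on the covariance operator.

\begin{proposition}\label{prop:coupling}
Let $\nu$ be log-concave on $\R^n$. Let $\nu^1,\nu^2$ have finite second moments and finite relative entropies $\KL_i=\KL(\nu^i|\nu)$. Fix $s>0$. Couple their processes by sampling $Y_s^1$ and $Y_s^2$ independently, and then driving both equations \eqref{eq:sde} by one Brownian motion $B$, independent of $(Y_s^1,Y_s^2)$. Put
\[
X^i=\lim_{t\to\infty}Y_t^i/t,\qquad M_t^i=a_{\nu^i}(t,Y_t^i).
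\]
Then, for every $t\ge s$,
\[
\big\|(X^1-M_t^1)-(X^2-M_t^2)\big\|^2\le2\|X^1-X^2\|\left(\frac{\|Y_s^1-Y_s^2\|}{t}+\frac{\sqrt{2\KL_1}+\sqrt{2\KL_2}}{\sqrt t}\right).
\]
\end{proposition}

\begin{proof}
Set $D_t=(Y_t^1-Y_t^2)/t$ and $b_t=M_t^1-M_t^2$, so that $D_\infty=X^1-X^2$. The Brownian terms cancel, and hence
\begin{equation}\label{eq:D}
\frac{d}{dt}(tD_t)=b_t .
\end{equation}
Each $X^i$ is a function of $Y_t^i$ and of the increments of $B$ after time $t$. Therefore $b_t=\EE[D_\infty|\mathcal F_t]$ in the joint filtration. It follows that $\|b_t\|$ is nondecreasing, and that
\begin{equation}\label{eq:pyth}
\|D_\infty-b_t\|^2=\|D_\infty\|^2-\|b_t\|^2\le2\|D_\infty\|\big(\|D_\infty\|-\|b_t\|\big).
\end{equation}
Integrating \eqref{eq:D} over $[s,t]$ gives
\begin{equation}\label{eq:early}
\|D_t\|\le\frac{\|Y_s^1-Y_s^2\|}{t}+\|b_t\|.
\end{equation}

For later times, put $e_t^i=M_t^i-a_\nu(t,Y_t^i)$. By (F3), $|b_t|\le|D_t|+|e_t^1|+|e_t^2|$. Since $t\dot D_t=b_t-D_t$, we have for almost every $t$
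\[
t\,\frac{d}{dt}|D_t|\le|e_t^1|+|e_t^2|.
\]
By Minkowski's inequality, the Cauchy--Schwarz inequality and (F4),
\begin{equation}\label{eq:late}
\|D_\infty\|\le\|D_t\|+\sum_{i=1}^2\int_t^\infty\|e_v^i\|\,\frac{dv}{v}\le\|D_t\|+\frac{\sqrt{2\KL_1}+\sqrt{2\KL_2}}{\sqrt t}.
\end{equation}
Insert \eqref{eq:early} and \eqref{eq:late} into \eqref{eq:pyth}.
\end{proof}

\section{Uniqueness of minimal measures}\label{sec:unique}
This section proves Theorem \ref{thm:main}, and we assume throughout that $\mathcal U\ne\emptyset$. In Section \ref{sub:split} we split a minimizer into a part that can be read from arbitrarily weak observations and an independent remainder. The law of the remainder is the same for all minimizers. Section \ref{sub:support} describes the support of a Gibbs measure, and Section \ref{sub:proof} uses it to show that the first part is affine.

\subsection{The fluctuation field}\label{sub:split}
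Let $\mu$ be a minimizer and let $\varphi\sim\mu$. Attach independent Brownian motions $W(e)$ in $\R^m$ to the edges. Let $\mathcal G_t$ be generated by the observations $s\nabla\varphi(e)+W_s(e)$, for all $s\le t$ and all $e$. Define, edge by edge,
\[
M_t=\EE[\varphi|\mathcal G_t],\qquad M=\EE\Big[\varphi\,\Big|\bigcap_{t>0}\mathcal G_t\Big],\qquad Z=\varphi-M .
\]
These are jointly stationary elements of $\Omega$, and $Z$ is centered. By reverse martingale convergence, $\nabla M_t(e)\to\nabla M(e)$ in $L^2$ as $t\downarrow0$.

Let $M_{t,N}$ be the conditional mean of $\varphi_{\Lambda_N}$ given only the observations on the edges of $\Lambda_N$. It depends only on their orthogonal projection onto $E_{\Lambda_N}$. So it is the process $a_{\mu_{\Lambda_N}}(t,Y_t)$ of Section \ref{sec:prelim}. Martingale convergence and stationarity give, for fixed $t>0$,
\begin{equation}\label{eq:finite}
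N^{-d}\big\|M_{t,N}-(M_t)_{\Lambda_N}\big\|^2\to0 .
\end{equation}

\begin{proposition}\label{prop:split}
Let $\mu$ and $\mu'$ be minimizers, with decompositions $\varphi=M+Z$ and $\varphi'=M'+Z'$. Then:
\begin{enumerate}[(a)]
\item $Z$ is independent of $M$, and $Z$ has the same law as $Z'$;
\item the finite-dimensional marginals of $Z$ are log-concave;
\item $S(Z)\ge S(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:coupling} in $E_{\Lambda_N}$ with $\nu=\nu_N$, $\nu^1=\mu_{\Lambda_N}$ and $\nu^2=\mu'_{\Lambda_N}$. Take $s<1$ and $t=s^{1/4}$. We have $\|X^i\|\le CN^{d/2}$ and $\|Y_s^i\|\le C\sqrt s\,N^{d/2}$. By Lemma \ref{lem:free}, $\KL_i=o(N^d)$. Hence
\[
\limsup_N N^{-d}\big\|(X^1-M_t^1)-(X^2-M_t^2)\big\|^2\le Cs^{1/4}.
\]
By \eqref{eq:finite} and the convergence of $M_t$ as $t\downarrow0$, the quantity $N^{-d}\|M_t^i-M_s^i\|^2$ tends to zero when first $N\to\infty$ and then $s\to0$. So the fields $Z^i=X^i-M_s^i$ satisfy
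\begin{equation}\label{eq:close}
\lim_{s\to0}\limsup_N N^{-d}\|Z^1-Z^2\|^2=0 .
\end{equation}
In the same iterated limit, $(Z^1,M_s^1)$ approximates $(Z,M)_{\Lambda_N}$ and $Z^2$ approximates $Z'_{\Lambda_N}$, with vanishing mean square error per edge. Note also that $Z^2$ is a function of $Y_s^2$ and $B$. It is therefore independent of $Y_s^1$.

(a) Let $F,G$ be bounded Lipschitz functions of finitely many gradients, and let $F_x,G_x$ be their translates. Whenever these depend only on edges of $\Lambda_N$,
\[
\EE\big[F_x(Z^2)G_x(M_s^1)\big]=\EE\big[F_x(Z^2)\big]\,\EE\big[G_x(M_s^1)\big].
\]
Average over $x$ and take the iterated limit. By \eqref{eq:close} we may replace $Z^2$ by $Z^1$ on the left. We obtain $\EE[F(Z)G(M)]=\EE[F(Z')]\,\EE[G(M)]$, which gives both claims.

(b) Let $\bar\nu_y$ be the centered translate of $\nu_{s,y}$. It is log-concave. Given $Y_s^1=y$, the law of $Z^1$ is the centered translate of $\nu^1_{s,y}$, while the law of $Z^2$ does not depend on $y$.

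By the chain rule, the average of $\KL(\nu^1_{s,y}|\nu_{s,y})$ over $y=Y_s^1$ is at most $\KL_1$. Centering does not increase $W_2$. So (F3) and the triangle inequality provide a value of $y$ with
\[
W_2\big(\operatorname{Law}(Z^2),\bar\nu_y\big)\le\|Z^1-Z^2\|+\sqrt{2\KL_1/s}.
\]
After division by $N^{d/2}$, the right side vanishes in the iterated limit. The same is then true of $N^{-d/2}W_2(\operatorname{Law}(Z'_{\Lambda_N}),\bar\nu_y)$.

Fix $L$ and restrict an optimal coupling to the translates of $\Lambda_L$ in $\Lambda_N$. Each edge lies in at most $L^d$ of them, so on the best translate the cost tends to zero. Thus the law of $Z'_{\Lambda_L}$ is a weak limit of marginals of log-concave measures, and it is log-concave.

(c) By (F2),
\[
h(Z^1)\ge h(X^1|Y_s^1)\ge h(\mu_{\Lambda_N})-CsN^d .
\]
Let $s=s_N\to0$ so slowly that $Z^1$ converges locally to $Z$, and apply Lemma \ref{lem:entropy}.
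\end{proof}

\subsection{The support of a Gibbs measure}\label{sub:support}
Call $\varphi\in\Omega$ \emph{interior} if $\varphi_{x+Q}$ lies in the interior of $\dom U$ for every $x$.

\begin{lemma}\label{lem:support}
Let $u\in\mathcal U$, and suppose that the support $\mathcal S$ of a Gibbs measure contains $\ell_u$. Then $\mathcal S$ contains every interior configuration $\ell_u+\psi$ with $\psi$ finitely supported.
\end{lemma}

\begin{proof}
Let $B$ be any box containing the support of $\psi$, and let $B^+$ be a box containing all cubes that meet $B$. Measure heights from a site of $B^+\setminus B$. For each $\delta>0$, with positive probability $\varphi$ is within $\delta$ of $\ell_u$ on $B^+\setminus B$.

Take $\delta$ small. On this event, every configuration in $B$ that is within $\delta$ of $\ell_u+\psi$ has finite energy, so the Gibbs kernel gives these configurations positive mass. Since $B$ is arbitrarily large and $\delta$ is arbitrarily small, $\ell_u+\psi\in\mathcal S$.
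\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:proof}
Fix $u\in\mathcal U$ and a subgradient $\tau$ of $\sigma$ at $u$. Subtract from $U$ the linear function $\sum_i\langle\tau e_i,\varphi(e_i)-\varphi(0)\rangle$. The result is again a convex interaction. It has the same Gibbs kernels and the same minimal measures, and its surface tension is smallest at $u$. We may therefore assume that a minimal measure $\mu$ of slope $u$ is a minimizer. We will show that there is no other minimizer, of any slope.

Write $\ell=\ell_u$, and decompose $\varphi\sim\mu$ as $M+Z$. We have $\EE M=\ell$, and $M$ is independent of $Z$. By Jensen's inequality, $\EE U(Z+\ell)\le\EE_\mu U$. Also $S(Z+\ell)=S(Z)\ge S(\mu)$. So $Z+\ell$ is a minimizer, and by Lemma \ref{lem:free} it is a Gibbs measure.

Let $\mathcal S$ be the support of $Z+\ell$. The support of a log-concave measure contains its mean, so Proposition \ref{prop:split}(b) gives $\ell\in\mathcal S$. Thus Lemma \ref{lem:support} applies.

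Now let $\mu'$ be any minimizer. By Proposition \ref{prop:split}(a), a sample of $\mu'$ can be written as
\[
\varphi'=\varphi^*+g,
\]
where $\varphi^*=Z'+\ell$ has the law of $Z+\ell$, and $g=M'-\ell$ is independent of $\varphi^*$. We claim that $g=0$ almost surely.

\smallskip
\emph{Case 1: $U$ is finite.} Adding an independent field does not decrease entropy, so $S(\varphi^*+g/2)\ge S(Z)$. Together with Proposition \ref{prop:split}(c) for $\mu'$, this gives
\[
\EE U(\varphi^*+g/2)\ge f_*+S(Z),\qquad \EE U(\varphi^*)=f_*+S(Z),\qquad \EE U(\varphi^*+g)\le f_*+S(Z).
\]
By convexity, the identity
\begin{equation}\label{eq:affine}
U(z)+U(z+v)=2U(z+v/2)
\end{equation}
holds almost surely for $(z,v)=(\varphi^*_Q,g_Q)$.

By Lemma \ref{lem:support}, $\varphi^*_Q$ has full support. Independence and continuity extend \eqref{eq:affine} to all $z\in E_Q$ and all $v$ in the support of $g_Q$. For such $v$, the function $j\mapsto U(jv/2)$ is affine on $\Z$. The quadratic lower bound on $U$ forces $v=0$. By stationarity, $g=0$.

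\smallskip
\emph{Case 2: $\dom U$ is bounded.} Let $\mathcal D$ be the closed convex set of configurations whose restriction to every cube lies in the closure of $\dom U$. Let $v\in\Omega$ be a point in the support of $g$. Since $\varphi'\in\mathcal D$ almost surely, independence gives
\begin{equation}\label{eq:shift}
\mathcal S+v\subset\mathcal D .
\end{equation}
In particular $\ell+v\in\mathcal D$. So $v$ has bounded gradients, and $|v(x)|\le C|x|$ if we normalize $v(0)=0$.

Suppose that $v\ne0$. Then $\alpha_*=\max\{\alpha:\ell+\alpha v\in\mathcal D\}$ lies in $[1,\infty)$. Put $\alpha=\alpha_*-\frac12$. Let $\chi_R(x)$ equal $1$ for $|x|\le R$, equal $0$ for $|x|\ge R^2$, and equal $2-\log|x|/\log R$ in between. On the cube $x+Q$,
\[
\ell+\alpha\chi_Rv=\ell+\alpha\chi_R(x)v+O(1/\log R),
\]
uniformly in $x$. The main term is a convex combination of $\ell$ and $\ell+\alpha_*v$ in which $\ell$ has weight at least $1/(2\alpha_*)$. Since $\ell$ is interior, the main term stays at a fixed positive distance from the complement of $\dom U$.

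Hence $\ell+\alpha\chi_Rv$ is interior for large $R$, and it belongs to $\mathcal S$ by Lemma \ref{lem:support}. Letting $R\to\infty$ gives $\ell+\alpha v\in\mathcal S$. Now \eqref{eq:shift} gives $\ell+(\alpha_*+\frac12)v\in\mathcal D$, which contradicts the definition of $\alpha_*$. So $g=0$.

\smallskip
In both cases every minimizer is the law of $Z+\ell$, which we call $\mu_u$. It is a Gibbs measure with log-concave marginals. As the only minimizer of the affine functional $f$, it is extreme among stationary measures, and so it is ergodic. This proves (i).

If $\sigma$ were affine on a nontrivial segment in $\mathcal U$ with midpoint $u$, then the minimal measures at both endpoints would be minimizers. They have different slopes, so this is impossible. This proves (ii).\qed

\begin{remark}\label{rem:free}
If $U$ is even, then $0\in\mathcal U$ and $\sigma$ is even, so we may take $\tau=0$ at $u=0$. By Lemma \ref{lem:free}, the free boundary measures $\nu_N$ then converge locally to $\mu_0$. This includes uniformly random Lipschitz maps $\Lambda_N\to\R^m$.
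\end{remark}

\section{Gibbs measures and finite volume}\label{sec:gibbs}
In this section we deduce Theorem \ref{thm:gibbs} by showing that the measures in its statement are minimal. To do so we paste a sample of $\mu_u$ into a large box. Since $\mu_u$ has log-concave marginals, its gradients have all moments.

We first recall that an ergodic field of slope $u$ with gradients in $L^p$ satisfies
\begin{equation}\label{eq:sublinear}
\big(\EE|\varphi(x)-\varphi(0)-ux|^p\big)^{1/p}=o(|x|).
\end{equation}
Indeed, $(\varphi(ne_i)-\varphi(0))/n$ converges in $L^p$ by the ergodic theorem. A shift changes it by $O(1/n)$ in $L^p$, so the limit is invariant and equals $ue_i$. Summing along a path parallel to the axes gives \eqref{eq:sublinear}.

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
(i) Let $\mu$ be an ergodic Gibbs measure of slope $u$ with gradients in $L^p$. Let $\varphi\sim\mu$ and $\varphi'\sim\mu_u$ be independent. Put $\Lambda=\Lambda_N$, and normalize both fields to vanish at a site just outside $\Lambda$.

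Fix a small $\eta>0$, and let $\Lambda'$ be the box of sites at distance more than $\eta N$ from $\Lambda^c$. Choose a $C/(\eta N)$-Lipschitz function $\chi:\Z^d\to[0,1]$ that equals $1$ on $\Lambda'$ and vanishes outside $\Lambda$. Define
\[
\hat\varphi=(1-\chi)\varphi+\chi\varphi'+\zeta .
\]
Here $\zeta$ vanishes outside $\Lambda$ and is constant on $\Lambda'$. That constant and the values of $\zeta$ on $\Lambda\setminus\Lambda'$ are independent and uniform on $[0,1]^m$, and independent of $(\varphi,\varphi')$.

Given $\varphi$, reveal the class of $\hat\varphi_{\Lambda'}$ modulo constants, then one height in $\Lambda'$, and then the remaining heights in $\Lambda$. The first step has entropy $h((\mu_u)_{\Lambda'})$. Each later step has nonnegative conditional entropy, because it contains a fresh uniform summand. Therefore
\[
h(\hat\varphi_\Lambda\mid\varphi_{\Lambda^c})\ge h\big((\mu_u)_{\Lambda'}\big).
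\]

Let $H_\Lambda$ be the sum of $U$ over the cubes that meet $\Lambda$. Each cube inside $\Lambda'$ contributes $\EE_{\mu_u}U$ to $\EE H_\Lambda(\hat\varphi)$. There are at most $C\eta N^d$ other cubes, and on them
\[
|\nabla\hat\varphi|\le|\nabla\varphi|+|\nabla\varphi'|+C+\frac{C|\varphi-\varphi'|}{\eta N}.
\]
By \eqref{eq:sublinear}, the last term tends to zero in $L^p$, uniformly over these cubes. So
\begin{equation}\label{eq:test}
\EE H_\Lambda(\hat\varphi)-h(\hat\varphi_\Lambda\mid\varphi_{\Lambda^c})\le N^d\big(\sigma(u)+C\eta+o(1)\big).
\end{equation}

The Gibbs kernel minimizes energy minus entropy for each boundary condition. Hence \eqref{eq:test} also holds with $\varphi$ in place of $\hat\varphi$. The heights in $\Lambda$ are determined by their class modulo constants and one boundary gradient, so $h(\varphi_\Lambda\mid\varphi_{\Lambda^c})\le h(\mu_\Lambda)+C$. Letting $N\to\infty$ and then $\eta\to0$ gives $f(\mu)\le\sigma(u)$. By Theorem \ref{thm:main}, $\mu=\mu_u$.

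(ii) Perform the same construction with $\varphi=\ell_u$, and extend $(\hat\varphi-\ell_u)_\Lambda$ periodically. The energy bound is unchanged. So is the entropy bound modulo constants, as one sees by conditioning on $\zeta$ at one site of $\Lambda\setminus\Lambda'$ and measuring heights from that site. By the Gibbs variational principle, the torus partition function satisfies
\[
-\log\mathcal Z_{N,u}\le N^d(\sigma(u)+o(1)).
\]

Restriction to $\Lambda_N$ is a volume-preserving affine bijection from torus configurations to $E_{\Lambda_N}$. Since $U$ is bounded below,
\[
\EE_{\kappa_N}H_N-h(\kappa_N)\le\KL(\kappa_N|\mu_{N,u})-\log\mathcal Z_{N,u}+CN^{d-1}\le N^d(\sigma(u)+o(1)).
\]
By Lemma \ref{lem:entropy} and translation invariance, the gradients have uniformly bounded second moments. Every subsequential weak limit has slope $u$ and free energy at most $\sigma(u)$. It therefore equals $\mu_u$.
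\end{proof}

\section{The Brascamp--Lieb inequality}\label{sec:BL}
The Hessian of $U$ may vanish on large sets, but its mean is positive definite. To prove Theorem \ref{thm:BL} we replace the Hessian by its mean and use uniqueness to absorb the error.

We need two results about a log-concave probability measure $\nu$ on a Euclidean space. We denote the Euclidean gradient by $D$, and put
\[
\|\rho\|_{-1}=\sup\big\{\Cov_\nu(\rho,F):\EE_\nu|DF|^2\le1\big\}.
\]
The first result is the $H^{-1}$ inequality of Barthe and Klartag \cite{BK}. If $X\sim\nu$, and $G$ is locally Lipschitz with $G,DG\in L^2(\nu)$, then
\begin{equation}\label{eq:BK}
\Var\big[G(X)-\langle\EE_\nu DG,X\rangle\big]\le\sum_i\|D_iG\|_{-1}^2 .
\end{equation}
The second is the Kannan--Lov\'asz--Simonovits theorem \cite{BKL,SZ,BaK}; see also \cite{Mi}. For a universal constant $K$,
\begin{equation}\label{eq:KLS}
\Var_\nu[F]\le K\,|\Cov(\nu)|_{\mathrm{op}}\,\EE_\nu|DF|^2 .
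\end{equation}

From now on $U$ is as in Theorem \ref{thm:BL}, and $\nu$ is the law of $\psi$ under $\mu_{N,u}$. We use the Dirichlet norm of the torus, so that $|DF|^2=\langle\partial F,(-\Delta)^{-1}\partial F\rangle$. Each gradient is log-concave with bounded second moment, so all its moments are bounded uniformly in $N$. Let $Y_t=t\psi+W_t$.

\begin{lemma}\label{lem:weak}
Let $\rho$ be a continuous function of $\varphi_Q$ with polynomial growth. Then
\[
\lim_{t\to0}\limsup_{N\to\infty}\Var\big[\EE[\rho|Y_t]\big]=0 .
\]
\end{lemma}

\begin{proof}
It suffices to prove convergence to zero along arbitrary sequences $t\to0$ and $N\to\infty$. Let $\varphi,\varphi'$ be conditionally independent samples given $Y_t$. The variance in the statement equals $\Cov(\rho(\varphi),\rho(\varphi'))$.

The law of the pair is translation-invariant. Its relative entropy with respect to $\mu_{N,u}\otimes\mu_{N,u}$ is
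\[
I(\psi;\psi')\le I(\psi;Y_t)\le CtN^d=o(N^d).
\]
The product measure is the torus model for the $\R^{2m}$-valued field with interaction $U(\varphi)+U(\varphi')$. By Theorem \ref{thm:gibbs}(ii), the pair and the product measure have the same limit. The moment bounds then show that the covariance tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BL}]
Let $\lambda=|\Cov(\nu)|_{\mathrm{op}}$, which is finite. By \eqref{eq:KLS}, it suffices to bound $\lambda$ uniformly in $N$.

Let $H$ be the torus Hamiltonian, and let $R_x$ be restriction to $x+Q$. Every edge lies in the same number $c_r$ of cubes. Thus
\[
\sum_xR_x^*R_x=c_r\Id,\qquad D^2H=\sum_xR_x^*\,D^2U(\varphi_{x+Q})\,R_x .
\]
By Lemma \ref{lem:support}, $\varphi_Q$ has full support under $\mu_u$. Since $U$ is not affine on any line, $\EE_{\mu_u}D^2U$ is positive definite. By Theorem \ref{thm:gibbs}(ii) and the moment bounds, $A=\EE_\nu D^2H$ satisfies $c\Id\preceq A\preceq C\Id$ for large $N$.

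Fix a vector $\theta$ and let $G=\langle DH,\theta\rangle$. Then $\EE_\nu DG=A\theta$, and integration by parts gives $\Var[G]=\langle A\theta,\theta\rangle$. Let $b$ be the largest value of $\|\rho\|_{-1}^2$ over the entries $\rho$ of the matrix $D^2U(\varphi_Q)$. The seminorm $\|\cdot\|_{-1}$ is Hilbertian and translation-invariant, and the map $(v_x)\mapsto\sum_xR_x^*v_x$ has norm $\sqrt{c_r}$. Therefore
\[
\sum_i\|D_iG\|_{-1}^2\le Cb\sum_x|R_x\theta|^2\le Cb|\theta|^2 .
\]
Now \eqref{eq:BK} gives $\Var[\langle A\theta,\psi\rangle]\le C(1+b)|\theta|^2$. Since $A\succeq c\Id$,
\begin{equation}\label{eq:lambda}
\lambda\le C(1+b).
\end{equation}

To estimate $b$, write
\[
\Cov(\rho,F)=\EE\big[\Cov(\rho,F\mid Y_t)\big]+\Cov\big(\EE[\rho|Y_t],F\big).
\]
We bound the first term by the Poincar\'e inequality in (F3), and the second by \eqref{eq:KLS}. This yields
\[
\|\rho\|_{-1}^2\le\frac{2\Var[\rho]}{t}+2K\lambda\Var\big[\EE[\rho|Y_t]\big].
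\]
There are finitely many entries $\rho$. By Lemma \ref{lem:weak} we can fix $t$ so small that, for all large $N$, inequality \eqref{eq:lambda} becomes
\[
\lambda\le C\Big(1+\frac1t\Big)+\frac\lambda2 .
\]
So $\lambda$ is bounded, which proves the variance inequality.

Finally, take $F$ to be a coordinate of $\psi(x)-\psi(0)$. Then $|DF|^2$ is the effective resistance between $0$ and $x$ in the torus. As $N\to\infty$ it tends to the effective resistance in $\Z^d$. The latter is bounded for $d\ge3$ and is $O(\log|x|)$ for $d=2$. Since $\mu_{N,u}\to\mu_u$, the bound on the heights follows.
\end{proof}

\end{document}
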